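\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\mc}{\mathfrak{c}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\ms}{\mathfrak{s}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\cI}{\mathcal{I}}
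\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Overa}{\overline{\mathfrak{S}}}
\newcommand{\Losa}{\overline{\mathfrak{M}}}
\newcommand{\tH}{t_{\mathrm{H}}}

\title{Loschmidt echo for deformed Wigner matrices at all perturbation strengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Loschmidt echo of an $N\times N$ deformed Wigner matrix $H_1$ and its deterministic perturbation $H_2=H_1+\Delta A$, for $\Delta\to0$ at any speed. Averaged over a narrow energy window, the echo becomes deterministic and follows one explicit law for each symmetry class. This is the law that St\"ockmann and Sch\"afer computed by supersymmetry for the mean over Gaussian $H_1$ and Gaussian $A$. In particular, we prove the transition from exponential to Gaussian decay at $\Delta\sim N^{-1/2}$ and the revival of the echo at the Heisenberg time.
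\end{abstract}

{\footnotesize \textit{Keywords:} Loschmidt echo, Heisenberg time, Universality, Eigenstate thermalization.

\textit{2020 Mathematics Subject Classification:} 60B20, 81Q50, 82C10.}

\section{Introduction}

Let a state $\psi_0$ evolve for a time $t$ under a Hamiltonian $H_1$, and then backwards for the same time under a slightly different Hamiltonian $H_2$. The quality of this time reversal is measured by the \emph{overlap function} and the \emph{Loschmidt echo},
\begin{equation}\label{eq:echo}
\mathfrak{S}(t):=\langle\psi_0,\ee^{\ii tH_2}\ee^{-\ii tH_1}\psi_0\rangle,\qquad \mathfrak{M}(t):=|\mathfrak{S}(t)|^2 .
\end{equation}
Since the work of Peres \cite{Peres}, their decay has been a standard probe of quantum chaos; see the review \cite{GPSZ}.

Two time scales compete in \eqref{eq:echo}. One is $1/\Gamma$, where $\Gamma$ is the rate given by Fermi's golden rule. The other is the \emph{Heisenberg time} $\tH$, which is $2\pi$ over the mean level spacing. For $\Gamma\tH\gg1$ the predicted decay is exponential, and for $\Gamma\tH\ll1$ it is Gaussian \cite{CT,JSB}. When $\Gamma\tH\sim1$, the echo lives long enough to resolve individual levels and there is no small parameter. St\"ockmann and Sch\"afer \cite{SS} treated this regime by supersymmetry. Taking $H_1$ and $H_2-H_1$ to be independent GOE ($\beta=1$) or GUE ($\beta=2$) matrices, they found that the mean overlap is an explicit function $f_\beta(\Gamma\tH,t/\tH)$. This function is in general not monotone: after it has decayed, the echo partially \emph{revives} at $t=\tH$. They expected this behavior to be generic.

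Rigorous results for such models concern the exponential regime. Erd\H{o}s, Henheik and Kolupaiev \cite{EHK} considered two deformations $H_j=D_j+W$ of one Wigner matrix and proved that the energy-averaged echo is close to $\ee^{-\Gamma t}$ for $1\ll t\lesssim\Delta^{-2}$, where $\Delta^2=\langle(D_1-D_2)^2\rangle$. They use a global law, and their error term does not reach times comparable with $\tH\sim N$. The two-resolvent local law of Cipolloni, Erd\H{o}s, Henheik and Kolupaiev \cite{decor} gives access to $\Delta\ge N^{-1/2+\epsilon}$. The critical regime $\Delta\sim N^{-1/2}$ lies below the scale of any local law.

\bigskip

Our main result (Theorem \ref{thm:main}) covers all these regimes. We take $H_1=D+W$ and $H_2=H_1+\Delta A$, with bounded deterministic $D$ and $A$. For \emph{every} sequence $\Delta\to0$, the echo averaged over a narrow bulk energy window satisfies
\begin{equation}\label{eq:informal}
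\Losa(t)\approx f_\beta(\Gamma\tH,t/\tH)^2\approx
\begin{cases}
\ee^{-\Gamma t}&\text{for}\quad\Delta\gg N^{-1/2},\\
\ee^{-2\Gamma t^2/(\beta\tH)}&\text{for}\quad\Delta\ll N^{-1/2}.
\end{cases}
\end{equation}
The first relation holds in probability, so it describes a single sample and not only the ensemble mean. There is no average over the perturbation, and the entries of $W$ may be discrete. The matrices $D$ and $A$ enter only through the two numbers $\Gamma$ and $\tH$. To our knowledge, the formulas of \cite{SS} have not been proved before, even for Gaussian matrices.

\bigskip

The proof for $\Delta\approx N^{-1/2}$ has three parts. First, we show that $A$ may be replaced by a Gaussian matrix that acts on a few consecutive levels and is independent of them. If $W$ has a small Gaussian component, then a rotation of a few consecutive eigenvectors hardly changes the density of $H_1$, by the eigenstate thermalization hypothesis (ETH) proved in \cite{equi}. This yields local rotation invariance in total variation. Such an invariance is a familiar heuristic \cite{FK}, and Gaussianity of eigenvector overlaps has been proved by dynamical methods in \cite{BY,BC,equi,BL}. Here we also need the joint law with the eigenvalues. Moreover, the distant levels contribute at leading order, and we show that they only produce a deterministic phase.

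Second, we prove that the Gaussian model has a self-averaging limit which depends only on the sine process. The principal value sums appearing here are controlled by an averaging argument for Herglotz functions, in the spirit of Aizenman and Warzel \cite{AW}.

Third, we compute this limit in a circular model. We use a finite-dimensional form of the relation between fidelity and parametric level correlations found by Kohler et al.~\cite{Kohler}, and the Jack polynomial expansion known from the Calogero--Sutherland model \cite{Ha,LPS}.

\subsection*{Notations}
The normalized trace of an $N\times N$ matrix is $\langle B\rangle$, its operator norm is $\|B\|$, and $\|B\|_{\HS}^2:=\Tr BB^*$. For index sets $I,J$ we write $B_{IJ}$ for the corresponding block and $B_J:=B_{JJ}$. A finite point configuration $\bx=(x_j)$ is identified with a diagonal matrix. The Poisson kernel is $P_y(x):=y/(\pi(x^2+y^2))$. The relations $\lesssim$ and $\sim$ hide constants that depend only on fixed parameters.

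An event holds \emph{with high probability} if its probability tends to one, and $X=\mathcal{O}_P(Y)$ means that $X/Y$ is tight. We write $X\prec Y$ or $X=\mathcal{O}_\prec(Y)$ if $\mathbf{P}(|X|>N^\xi Y)\le N^{-C}$ for all fixed $\xi,C>0$ and large $N$, uniformly in deterministic parameters. For variables bounded by a power of $N$, such estimates may be integrated over the parameters and pass to expectations.

\section{Main results}\label{sec:main}

\begin{assumption}[Wigner matrix]\label{ass:W}
The $N\times N$ matrix $W$ is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with independent entries up to the symmetry. The diagonal and off-diagonal entries are distributed as $N^{-1/2}\chi_{\rm d}$ and $N^{-1/2}\chi_{\rm od}$. These variables are centered, have finite moments of all orders, and satisfy $\E\chi_{\rm d}^2=\E|\chi_{\rm od}|^2=1$. If $\beta=2$, then also $\E\chi_{\rm od}^2=0$.
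\end{assumption}

We study $H_1=D+W$ and $H_2=H_1+\Delta A$. Let $M(z)$ solve the Matrix Dyson equation (MDE)
\begin{equation}\label{eq:MDE}
-M(z)^{-1}=z-D+\langle M(z)\rangle,\qquad \Im z\,\Im M(z)>0 .
\end{equation}
For real $E$ put $M(E):=M(E+\ii0)$ and $\rho(E):=\pi^{-1}\langle\Im M(E)\rangle$.

\begin{assumption}[Perturbation and energy window]\label{ass:A}
Fix $L,\kappa,\epsilon>0$.
\begin{itemize}
\item[(i)] The matrices $D,A$ are deterministic and Hermitian, and real if $\beta=1$. They satisfy $\|D\|,\|A\|\le L$, $\langle A\rangle=0$ and $\langle A^2\rangle=1$. The strength $\Delta=\Delta_N>0$ tends to zero.
\item[(ii)] The energy $E_0$ satisfies $\rho_0:=\rho(E_0)\ge\kappa$. The width $\eta_0$ satisfies $\eta_0\ge N^{-1+\epsilon}$ and $\eta_0=o(\Delta+N^{-1/2})$.
\item[(iii)] The profile $\varphi$ is a fixed, locally Riemann integrable function with $0\le\varphi(x)\le L/(1+x^2)$ and $\int\varphi>0$.
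\end{itemize}
\end{assumption}

Let $\lambda_i,u_i$ be the eigenvalues and orthonormal eigenvectors of $H_1$. Let $p_i$ be proportional to $\varphi((\lambda_i-E_0)/\eta_0)$, with $\sum_ip_i=1$. The averaged overlap and echo are
\begin{equation*}
\Overa(t):=\sum_ip_i\langle u_i,\ee^{\ii tH_2}\ee^{-\ii tH_1}u_i\rangle,\qquad\Losa(t):=|\Overa(t)|^2 .
\end{equation*}
For $\varphi(x)=1/(1+x^2)$, this is the averaged echo of \cite{EHK} up to a factor $1+o(1)$.

Next we define the parameters of the limit. Set $\ma(E):=\langle A\Im M(E)\rangle/\langle\Im M(E)\rangle$. With $M=M(E_0)$ and $\Ao=A-\ma(E_0)$, let
\begin{equation}\label{eq:c}
\mc:=\frac1{\pi\rho_0}\left(\langle(\Im M)\Ao M\Ao\rangle+\frac1{2\ii}\frac{\langle M^2\Ao\rangle^2}{1-\langle M^2\rangle}\right),\qquad\sigma^2:=\frac{\Im\mc}{\pi\rho_0}.
\end{equation}
The number $\sigma^2$ is the ETH variance of \cite{equi}, and $\sigma\sim1$ (see Appendix \ref{app:f}). For $D=0$ it equals one. The \emph{rate}, the \emph{Heisenberg time} and the \emph{shift} are
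\begin{equation*}
\Gamma:=2\pi\rho_0\sigma^2\Delta^2,\qquad\tH:=2\pi N\rho_0,\qquad\ms:=\Delta\ma(E_0)-\Delta^2\Re\mc .
\end{equation*}
Finally, the functions of \cite{SS} are given by $f_\beta(\Lambda,0):=1$ and, for $\tau>0$,
\begin{align}
f_2(\Lambda,\tau)&:=\frac1{\tau^2}\int_0^{\tau\wedge1}Q\,\ee^{-\Lambda Q/2}\,\rd u,\qquad Q:=\tau(1+\tau-2u),\label{eq:f2}\\
f_1(\Lambda,\tau)&:=2\int_{(\tau-1)_+}^\tau\rd u\int_0^u\rd v\,\frac{v(\tau-u)(1-\tau+u)\,Q\,\ee^{-\Lambda Q/2}}{(\tau^2-v^2)^2\sqrt{(u^2-v^2)((u+1)^2-v^2)}},\label{eq:f1}
\end{align}
where $Q:=(2u+1)\tau-\tau^2+v^2$ in \eqref{eq:f1}.

\begin{theorem}[Universal law of the Loschmidt echo]\label{thm:main}
Under Assumptions \ref{ass:W} and \ref{ass:A}, the error
\begin{equation*}
\cE(t):=\big|\ee^{-\ii t\ms}\,\Overa(t)-f_\beta(\Gamma\tH,t/\tH)\big|
\end{equation*}
satisfies the following, in probability as $N\to\infty$.
\begin{itemize}
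\item[(i)] \textnormal{[Decay time scale]} For every fixed $K>0$,
\begin{equation}\label{eq:main}
\sup\big\{\cE(t)\,:\,t\ge0,\ \Gamma t(1+t/\tH)\le K\big\}\longrightarrow0 .
\end{equation}
\item[(ii)] \textnormal{[All time scales]} $\displaystyle\sup_{t_1>0}\frac1{t_1}\int_0^{t_1}\cE(t)\,\rd t\longrightarrow0$.
\end{itemize}
\end{theorem}

There is no lower bound on $\Delta$. The times in \eqref{eq:main} extend to order $\min\{\Delta^{-2},\sqrt N/\Delta\}$, which may be arbitrarily large compared with $\tH$. Together with Lemma \ref{lem:f} below, the theorem immediately gives the following.

\begin{corollary}[Three regimes]\label{cor:regimes}
For the times in \eqref{eq:main}, the following hold up to errors that tend to zero in probability.
\begin{itemize}
\item[(i)] \textnormal{[Exponential decay]} If $\sqrt N\Delta\to\infty$, then $\Losa(t)=\ee^{-\Gamma t}$.
\item[(ii)] \textnormal{[Gaussian decay]} If $\sqrt N\Delta\to0$, then $\Losa(t)=\ee^{-2\Gamma t^2/(\beta\tH)}$.
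\item[(iii)] \textnormal{[Revival]} If $\Gamma\tH\to\Lambda\in[1,\infty)$, then $\Losa(\tau\tH)\le\ee^{-\Lambda\tau|1-\tau|}$ for all $\tau$, while $\Losa(\tH)\ge c\Lambda^{-8/\beta}$ with an absolute constant $c>0$.
\end{itemize}
\end{corollary}

The averaging can be removed for typical states with the given energy profile.

\begin{corollary}[Pure states]\label{cor:pure}
Let $\psi_0=\sum_i\sqrt{p_i}\,\omega_iu_i$, where the $\omega_i$ are independent uniform phases, independent of $W$. For every sequence of times $t=t_N$ as in \eqref{eq:main}, the echo \eqref{eq:echo} satisfies $\mathfrak{M}(t)-f_\beta(\Gamma\tH,t/\tH)^2\to0$ in probability.
\end{corollary}

\begin{proof}
The echo operator is unitary, so $\E_\omega|\mathfrak{S}(t)-\Overa(t)|^2\le\max_ip_i$. This maximum is $\mathcal{O}_\prec((N\eta_0)^{-1})$ by Proposition \ref{prop:input}(a).
\end{proof}

\begin{remark}[Scope]
By conditioning, $A$ may be a Wigner matrix independent of $W$. The statements on $\Losa$ also hold for the GOE, whose diagonal variance is $2/N$: move an independent half of this variance into $D$ and condition on it. Thus the model of \cite{SS} is included.

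The bound $\|A\|\le L$ is more restrictive than the hypothesis of \cite{EHK}, since it excludes perturbations of low rank. Our errors are $o(1)$, so we do not determine the height of the plateau at which the echo finally saturates.
\end{remark}

Section \ref{sec:proof} proves Theorem \ref{thm:main}, given two propositions on the critical regime. These are proved in Sections \ref{sec:replace}--\ref{sec:circ}. Three more routine arguments are in Appendix \ref{app}.

\section{Convergence of the strength function: Proof of Theorem \ref{thm:main}}\label{sec:proof}

By \eqref{eq:MDE}, $M=M(E_0)$ is normal and
\begin{equation}\label{eq:Mfacts}
\Im M=\pi\rho_0MM^*\sim1,\qquad\langle MM^*\rangle=1,\qquad\Re(1-\langle M^2\rangle)=2\langle(\Im M)^2\rangle\sim1 .
\end{equation}
By the implicit function theorem, $M$ therefore depends smoothly on the energy, on $D$ and on the variance of $W$, with bounded derivatives. We call a small fixed neighborhood of $E_0$ the \emph{bulk}. Shifting the energy, we may assume that $\langle D\rangle=0$.

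\begin{proposition}[Known results]\label{prop:input}
Let $G(z):=(H_1-z)^{-1}$. Consider spectral parameters with real parts in the bulk and imaginary parts of modulus $\mathcal{O}(1)$. Let $\eta$ be the smallest such modulus, and assume $\eta\ge N^{-1+\xi}$ for some $\xi>0$.
\begin{itemize}
\item[(a)] \cite[Theorem 2.2, Corollaries 2.5, 2.6]{EKS} We have $\langle G-M\rangle\prec(N\eta)^{-1}$ and $(G-M)_{ab}\prec(N\eta)^{-1/2}$. Bulk eigenvalues are within $\mathcal{O}_\prec(1/N)$ of the corresponding quantiles of $\rho$. Uniformly for $E$ in the bulk, the correlation functions of $\{N\rho(E)(\lambda_j-E)\}$ converge vaguely to those of the $\mathrm{Sine}_\beta$ process of unit density.
\item[(b)] \cite[Theorem 2.7]{equi}, combined with (a). For bounded deterministic $B$ and all $\lambda_i,\lambda_j$ in the bulk,
\[
\langle u_i,Bu_j\rangle-\delta_{ij}\langle B\Im M(\lambda_i)\rangle/\langle\Im M(\lambda_i)\rangle\prec N^{-1/2}.
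\]
\item[(c)] \cite[Proposition 4.4]{equi} Let $|z_1-E|,|z_2-E|\le r$ with $r$ small, and write $G_j=G(z_j)$, $M_j=M(z_j)$. There are scalars $\ma_j=\ma(E)+\mathcal{O}(r)$ such that $A_j:=A-\ma_j$ satisfy $\langle(G_1-M_1)A_0\rangle\prec(N\sqrt\eta)^{-1}$ and
\[
\langle G_1A_1G_2A_2\rangle-\langle M_1A_1M_2A_2\rangle-\frac{\langle M_1A_1M_2\rangle\langle M_1M_2A_2\rangle}{1-\langle M_1M_2\rangle}\prec\frac1{\sqrt{N\eta}} .
\]
\item[(d)] \cite[Theorem 3.2]{decor} Let $G'$ and $M'$ be the resolvent of $H_2$ and the solution of its MDE. Then
\[
\langle G(z_1)G'(z_2)\rangle-\frac{\langle M(z_1)M'(z_2)\rangle}{1-\langle M(z_1)M'(z_2)\rangle}\prec\frac1{\sqrt{N\eta}\,\Delta^2}.
\]
\end{itemize}
\end{proposition}

The estimates in (a)--(c) depend on the entry distributions only through moment bounds, so these distributions may vary with $N$. They do not require the diagonal variance to be exactly $1/N$, and (a) does not require identically distributed entries.

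\subsection{Step (i): Reduction to Stieltjes transforms}
Define
\begin{equation*}
s:=\sqrt N\rho_0\sigma\Delta,\qquad\mg:=s+s^2,\qquad\gamma:=\frac{\mg}{N\rho_0}\sim\Delta^2+\frac{\Delta}{\sqrt N}.
\end{equation*}
Then $\Gamma\tH=4\pi^2s^2$, and Assumption \ref{ass:A}(ii) gives $\Delta\eta_0=o(\gamma)$. In the time variable $u=\gamma t$, the claimed limit is
\begin{equation*}
\phi_s(u):=f_\beta\Big(4\pi^2s^2,\frac u{2\pi\mg}\Big),\qquad\text{and we set}\qquad\phi_0(u):=\ee^{-u^2/\beta},\quad\phi_\infty(u):=\ee^{-\pi u}.
\end{equation*}
The next lemma is proved in Appendix \ref{app:f}.

\begin{lemma}[Properties of $f_\beta$]\label{lem:f}
We have $0\le f_\beta(\Lambda,\tau)\le\ee^{-\Lambda\tau|1-\tau|/2}$, and $f_\beta(\Lambda,1)\gtrsim\Lambda^{-4/\beta}$ for $\Lambda\ge1$. The map $(s,u)\mapsto\phi_s(u)$ is continuous on $[0,\infty]\times[0,\infty)$, and $\int_0^\infty\phi_s\lesssim1$ uniformly in $s$.
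\end{lemma}

Passing to subsequences, we assume from now on that $s\to s_*\in[0,\infty]$. Fix $w$ with $\Im w>0$ and put
\begin{equation*}
g_i:=\gamma\big\langle u_i,G'(\lambda_i+\ms+\gamma w)u_i\big\rangle,\qquad S_{s}(w):=\ii\int_0^\infty\ee^{\ii wu}\phi_s(u)\,\rd u .
\end{equation*}
Note that $|g_i|\le1/\Im w$. Moreover $S_\infty(w)=-1/(w+\ii\pi)$, and $S_0$ is the Stieltjes transform of the centered Gaussian law with variance $2/\beta$.

\begin{proposition}\label{prop:key}
Let $\cI$ be an interval of length $|\cI|\sim\eta_0$ within distance $\mathcal{O}(\eta_0)$ of $E_0$. Then, in probability,
\[
Z:=\frac1{N\rho_0|\cI|}\sum_{\lambda_i\in\cI}g_i\longrightarrow S_{s_*}(w).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda'_j,u'_j$ be the eigenpairs of $H_2$. The rescaled \emph{strength function} is the probability measure
\[
\nu_N:=\sum_{i,j}p_i|\langle u_i,u_j'\rangle|^2\,\delta_{(\lambda_j'-\lambda_i-\ms)/\gamma}.
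\]
Its Fourier transform at $\gamma t$ is $\ee^{-\ii t\ms}\Overa(t)$, and its Stieltjes transform is $\sum_ip_ig_i$. Since $\Im\langle G(E_0+\ii R\eta_0)\rangle\lesssim1$ with high probability, the weights $p_i$ with $|\lambda_i-E_0|>R\eta_0$ sum to $\mathcal{O}(1/R)$. On $[-R,R]$ we approximate $\varphi$ by step functions from above and below. Proposition \ref{prop:key} and rigidity then give $\sum_ip_ig_i\to S_{s_*}(w)$.

Along a further subsequence, this holds almost surely on a countable dense set of $w$. Hence $\nu_N$ converges vaguely to a measure $\nu$ with Stieltjes transform $S_{s_*}$. Its mass is $\lim_{y\to\infty}-\ii yS_{s_*}(\ii y)=\phi_{s_*}(0)=1$, so the convergence is weak. By uniqueness of Laplace transforms, the characteristic function of $\nu$ equals $\phi_{s_*}$ on $[0,\infty)$. Characteristic functions converge locally uniformly, and the times in \eqref{eq:main} satisfy $\gamma t\lesssim1$. With Lemma \ref{lem:f}, this proves (i).

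The same convergence proves (ii) for $\gamma t_1\le K$. For $\gamma t_1\ge K$ we have
\[
\frac1{t_1}\int_0^{t_1}\Losa(t)\,\rd t\le\frac{\ee}{t_1}\int_0^\infty\ee^{-t/t_1}\Losa(t)\,\rd t\le\ee\iint\frac{\nu_N(\rd x)\nu_N(\rd y)}{1+K^2(x-y)^2}.
\]
The right side converges to $\ee K^{-1}\int_0^\infty\ee^{-u/K}\phi_{s_*}(u)^2\rd u\lesssim1/K$. The time average of $f_\beta$ is also $\mathcal{O}(1/K)$, by Lemma \ref{lem:f}. Now let $K\to\infty$.
\end{proof}

For the proof of Proposition \ref{prop:key} we fix the scales
\begin{equation*}
T:=N^{-1/10},\qquad\ell:=N^{1/20},\qquad k:=N^{\min\{\epsilon,1/1000\}},
\end{equation*}
and a constant $\delta>0$ that is sufficiently small in terms of $\epsilon$. In expressions $N^{C\delta}$, the constant $C$ is absolute. We treat the cases $s\ge N^\delta$, $N^{-\delta}\le s\le N^\delta$ and $s\le N^{-\delta}$ in turn.

In the first two cases we use the smoothed quantity
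\begin{equation}\label{eq:Zeta}
Z_\eta:=\frac{\gamma}{\pi\rho_0|\cI|}\int_\cI\big\langle\Im G(E+\ii\eta)\,G'(E+\ms+\gamma w)\big\rangle\,\rd E,\qquad\eta\lesssim N^{-\delta}\min\{\gamma,\eta_0\}.
\end{equation}
It satisfies $Z_\eta-Z\to0$ in probability. To see this, expand the trace in the basis $u_i$. Replacing $E$ by $\lambda_i$ in $G'$ changes $\gamma G'$ by $\mathcal{O}(1\wedge|E-\lambda_i|/\gamma)$, and the integral of this against $P_\eta(E-\lambda_i)$ is $o(1)$. Furthermore, $\sum_i|\mathbf1_\cI*P_\eta-\mathbf1_\cI|(\lambda_i)\prec1+N\eta$ by rigidity.

\subsection{Step (ii): Strong perturbations}
Let $s\ge N^\delta$. This case is a short consequence of \cite{decor} and of the resolvent identity for $M$ used in \cite{EHK}. Take $\eta=N^{-1+\delta}$. By Proposition \ref{prop:input}(d), we may replace the traces in \eqref{eq:Zeta} by their deterministic approximations.

Fix $E\in\cI$, and write $M=M(E)$, $M'=M'(E+\ms+\gamma w)$ and $\Ao=A-\ma(E)$. Put
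\[
\zeta:=\ms-\Delta\ma(E)+\gamma w=\gamma w-\Delta^2\Re\mc+o(\gamma).
\]
Subtracting the two MDEs gives
\begin{gather*}
M'=M-\Delta M\Big(\Ao+\frac{\langle M^2\Ao\rangle}{1-\langle M^2\rangle}\Big)M+\mathcal{O}(\Delta^2),\\
\langle M'-M^*\rangle\,(1-\langle M^*M'\rangle)=\langle M^*(\zeta-\Delta\Ao)M'\rangle .
\end{gather*}
Insert the first formula into the right side of the second. By \eqref{eq:Mfacts} and $\langle MM^*\Ao\rangle=0$, the result is $\zeta+\Delta^2\mc+o(\gamma)=\gamma(w+\ii\pi+o(1))$. Hence
\[
1-\langle M^*M'\rangle=\frac{\gamma(w+\ii\pi+o(1))}{2\pi\ii\rho_0},\qquad\text{while}\qquad|1-\langle MM'\rangle|\gtrsim1 .
\]
Replacing $M$ by $M(E+\ii\eta)$ changes these quantities by $\mathcal{O}(\eta)=o(\gamma)$. Therefore $Z_\eta\to-1/(w+\ii\pi)$, as claimed.

\subsection{Step (iii): Critical perturbations}\label{sec:crit}
Let $N^{-\delta}\le s\le N^\delta$, so that $\eta_0\le N^{-1/2+\delta}$. We first give $W$ a Gaussian component. Set $T':=T$ off the diagonal and $T':=2T/\beta$ on it. Multiply each independent entry of $W$ by an independent variable that equals $(1-T')^{-1}$ with probability $(1-T')^3$ and vanishes otherwise. Call the result $W'$, and let $W_G$ be an independent GOE or GUE matrix with off-diagonal variance $1/N$.

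The entries of $W'+\sqrt TW_G$ have the same first three moments as those of $W$. Their fourth moments differ by $\mathcal{O}(TN^{-2})$. The following lemma is proved in Appendix \ref{app:gft}.

\begin{lemma}[Comparison]\label{lem:gft}
In the critical case, it suffices to prove Proposition \ref{prop:key} with $W$ replaced by $W'+\sqrt TW_G$.
\end{lemma}

We make this replacement for the rest of this step and in Sections \ref{sec:replace} and \ref{sec:gauss}. Let $U=(u_1,\dots,u_N)$, with independent uniform signs or phases attached to the columns. For $E\in\cI$, introduce the microscopic variables
\begin{equation*}
x_j:=N\rho_0(\lambda_j-E),\qquad Y:=\frac{\sqrt N}{\sigma}U^*(A-\ma(E))U,\qquad\mb:=\frac{\Re\mc}{\rho_0\sigma^2}.
\end{equation*}
Then $N\rho_0U^*(H_2-\ms-E)U=\bx+sY+s^2\mb$, up to a scalar of size $o(\mg)$.

By Proposition \ref{prop:input}(a), an interval $I\subset[-\ell,\ell]$ contains $|I|+\mathcal{O}_\prec(1)$ of the points $x_j$. By part (b), for $\lambda_i,\lambda_j$ in the bulk,
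\begin{equation}\label{eq:ETH}
Y_{ij}\prec1+\delta_{ij}|x_i|N^{-1/2}.
\end{equation}
Using $\|Y\|\lesssim\sqrt N$ for the remaining indices, we obtain, for $\lambda_i$ in the bulk,
\begin{equation}\label{eq:apriori}
\sum_j\frac1{1+|x_j|}\prec1,\qquad\sum_j\frac{|Y_{ij}|^2}{1+|x_j|}\prec1,\qquad\sum_{j,l}\frac{|Y_{jl}|^2}{(1+|x_j|)(1+|x_l|)}\prec1 .
\end{equation}

For any finite configuration $\bx$ and a Hermitian matrix $V$ of the same size, define
\begin{equation*}
g_i(\bx,V):=\mg\,(\bx+sV-x_i-\mg w)^{-1}_{ii},\qquad Z_R(\bx,V):=\frac1{2R}\sum_{|x_i|\le R}g_i(\bx,V).
\end{equation*}
In particular, $g_i=g_i(\bx,Y+s\mb)+o(1)$. Let $J:=\{j:|x_j|\le k\}$. Throughout, $X$ denotes a GOE or GUE matrix of the appropriate size, with off-diagonal variance one and independent of the configuration.

\begin{proposition}[Gaussian replacement]\label{prop:replace}
Fix $R\ge1$ and a smooth, compactly supported function $\Psi$ on $\mathbf{C}$. Uniformly in $E\in\cI$,
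\[
\E\Psi\big(Z_R(\bx,Y+s\mb)\big)-\E\Psi\big(Z_R(\bx_J,X)\big)\longrightarrow0 .
\]
\end{proposition}

\begin{proposition}[Limit of the Gaussian model]\label{prop:gauss}
Let $E$ be uniform on $\cI$ and independent of all matrices. Then
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\E\big|Z_R(\bx_J,X)-S_{s_*}(w)\big|=0 .
\]
\end{proposition}

For fixed $R$, both variables $Z_R$ are bounded by a multiple of $\#\{j:|x_j|\le R\}$. This count has a bounded second moment by Proposition \ref{prop:input}(a), so both variables are uniformly integrable. Proposition \ref{prop:gauss} therefore also holds for $Z_R(\bx,Y+s\mb)$. By rigidity, the average of the latter over $E\in\cI$ is $Z+o(1)$. This proves Proposition \ref{prop:key} in the critical case.

\subsection{Step (iv): Weak perturbations}
Let $s\le N^{-\delta}$, so that $\eta_0=o(N^{-1/2})$. We return to the original $W$ and define $\bx,Y$ with $E=E_0$. They do not depend on $\Delta$. For $\lambda_i\in\cI$, the bound \eqref{eq:ETH} implies \eqref{eq:apriori} with the weights centered at $x_i$.

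Suppose that $|x_j-x_i|\ge N^{-\delta/4}$ for all $j\ne i$. On the complement of the index $i$, the third bound in \eqref{eq:apriori} gives
\[
\big\||\bx-x_i|^{-1/2}(sY+s^2\mb-\mg w)|\bx-x_i|^{-1/2}\big\|\prec sN^{\delta/4}.
\]
The Schur complement formula and the second bound then yield
\[
g_i=\frac{\mg}{sY_{ii}-\mg w+\mathcal{O}_\prec(s^2N^{\delta/4})}=\frac1{Y_{ii}-w}+o(1).
\]
By the convergence of the two-point function, the expected fraction of indices in $\cI$ that violate the gap condition tends to zero. So, up to an error that vanishes in probability, $Z$ has the same value for all $s\le N^{-\delta}$. For $s=N^{-\delta}$ it converges to $S_0(w)$ by Step (iii). This completes the proof of Proposition \ref{prop:key}. \qed

\section{Gaussian replacement: Proof of Proposition \ref{prop:replace}}\label{sec:replace}

Fix $E\in\cI$ and write $\Ao=A-\ma(E)$. All estimates in this section are uniform in $E$.

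\subsection{Local rotation invariance}

\begin{lemma}\label{lem:Haar}
Let $I=\{i:|x_i|\le n\}$ with $n\le\ell$. Given $(\bx,U)$, let $O$ be Haar orthogonal ($\beta=1$) or Haar unitary ($\beta=2$) on the coordinates in $I$, and the identity on the others. Then the total variation distance between the laws of $(\bx,U)$ and $(\bx,UO)$ tends to zero.
\end{lemma}

\begin{proof}
Let $V:=D+W'$ and $\lambda:=\operatorname{diag}(\lambda_i)$. Given $V$, the pair $(\lambda,U)$ has the density
\[
q(\lambda,U)=h_V(\lambda)\exp\Big(\frac{\beta N}{2T}\Tr\lambda U^*VU\Big)
\]
with respect to Lebesgue measure times Haar measure. The density of $(\lambda,UO)$ is $\E_Oq(\lambda,UO^*)$. So the distance is at most $\E(1-q(\lambda,UO^*)/q(\lambda,U))_+$, and
\begin{equation}\label{eq:ratio}
\log\frac{q(\lambda,UO^*)}{q(\lambda,U)}=\frac{\beta N}{2T}\Tr\big[(O_I^*\lambda_IO_I-\lambda_I)(U^*VU)_I\big].
\end{equation}
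The first matrix under the trace is traceless and has Hilbert--Schmidt norm $\prec\ell^{3/2}/N$.

For the second, write $U^*VU=\lambda-\sqrt T\,U^*W_GU$ and condition on $W_G$ instead of $V$. Then $H_1$ is the Wigner matrix $W'$ deformed by $D+\sqrt TW_G$. This deformation is a small perturbation of $D$, so $E$ remains in the bulk. Proposition \ref{prop:input}(b) with $B=W_G$ shows that $(U^*VU)_I$ is a scalar plus a matrix with entries $\prec N^{-1/2}$. The scalar does not contribute to \eqref{eq:ratio}. Hence \eqref{eq:ratio} is $\prec\ell^{5/2}T^{-1}N^{-1/2}\le N^{-1/4}$, uniformly in $O$.
\end{proof}

\subsection{Weighted bounds}
For a configuration $\bx$ and $\omega\ge1$, define
\[
\cK_\omega:=|\bx-\ii\omega|^{-1/2},\qquad\|V\|_\omega:=\|\cK_\omega V\cK_\omega\| .
\]
Bounding the operator norm by the Hilbert--Schmidt norm, we have for random $V$ and fixed $\bx$
\begin{equation}\label{eq:entry}
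\E\|V\|_\omega^2\le(\Tr\cK_\omega^2)^2\max_{j,l}\E|V_{jl}|^2 .
\end{equation}

\begin{lemma}[Stability]\label{lem:stab}
Let $V=V^*$ satisfy $\|V\|_\omega\le1/2$. Let $|z|\le\omega$ and $\eta=\Im z>0$. If $\cE$ is any matrix with $\|\cE\|_\omega\le\eta/(52\omega)$, then
\[
\big\|(\bx+V-z-\cE)^{-1}-(\bx+V-z)^{-1}\big\|\lesssim\omega\eta^{-2}\|\cE\|_\omega .
\]
\end{lemma}

\begin{proof}
Write $\cK=\cK_\omega$, $R=(\bx+V-z)^{-1}$ and $R_0=(\bx+V-\ii\omega)^{-1}$. A Neumann series gives $\|\cK^{-1}R_0\cK^{-1}\|\le2$, and hence $\|\cK^{-1}R_0\|,\|R_0\cK^{-1}\|\le2\omega^{-1/2}$. From
\[
R=R_0+(z-\ii\omega)R_0^2+(z-\ii\omega)^2R_0RR_0
\]
we get $\|\cK^{-1}R\cK^{-1}\|\le26\omega/\eta$. Now expand in $\cE$ and use $\|\cK\|^2\le1/\omega$.
\end{proof}

The entrywise bound \eqref{eq:ETH} only gives $\|Y\|_\omega\prec1$. It does not exclude that $Y$ is locally of rank one, in which case it would not be Gaussian. The next lemma excludes this. Its proof uses the characteristic flow \cite{Pastur,vSW}, which is by now a standard tool for resolvent chains \cite{decor,CEH}.

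\begin{lemma}\label{lem:norm}
For $N^\delta\le\omega\le\ell$, we have $\|Y\|_\omega\le\omega^{-1/10}$ with high probability.
\end{lemma}

\begin{proof}
Let $Q_r:=r/(\bx^2+r^2)$ and $Q_\infty:=1/N$. Then $\cK_\omega^2\lesssim Q_\infty+\sum_rQ_r$, where $r$ runs over the numbers $2^m\omega\le cN$, $m\ge0$, and $c$ is small. Thus $\|Y\|_\omega$ is bounded by a multiple of the sum of the $\mathcal{O}(\log^2N)$ norms $\|Q_r^{1/2}YQ_{r'}^{1/2}\|$. Those involving $Q_\infty$ are $\mathcal{O}(\omega^{-1/2})$. By Markov's inequality, it suffices to prove for finite $r,r'$ that
\begin{equation}\label{eq:four}
\E\Tr(Q_rYQ_{r'}Y)^2\prec\omega^{-1/2}.
\end{equation}
This trace is $\mathcal{O}(N^{-2})$ times a signed sum of sixteen traces $\Tr\prod_{p=1}^4(G(z_p)\Ao)$. Here $\Re z_p=E$ and $|\Im z_p|\gtrsim\omega/N$.

Let $\mathfrak{B}_t$ be a matrix Brownian motion with $\mathfrak{B}_T=\sqrt TW_G$. For $0\le t\le T$, set
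\[
H_t:=D+W'+\mathfrak{B}_t,\qquad z_{p,t}:=z_p+(T-t)\langle M(z_p)\rangle,\qquad G_p:=(H_t-z_{p,t})^{-1}.
\]
The off-diagonal variance of $H_t$ is $(1-T+t)/N$, and the solution of its MDE at $z_{p,t}$ is $M(z_p)$. We have $|\Im z_{p,t}|\gtrsim\eta_t:=\omega/N+T-t$.

At a bulk eigenvalue $\lambda$ of $H_t$, the diagonal term in Proposition \ref{prop:input}(b) for $B=\Ao$ is $\mathcal{O}(|\lambda-E|+T-t)$. This is $\mathcal{O}(|\lambda-z_{p,t}|)$ for each $p$. As in \eqref{eq:apriori}, it follows that
\begin{equation}\label{eq:HS}
\Tr|G_p|\prec N,\qquad\big\||G_p|^{1/2}\Ao|G_q|^{1/2}\big\|_{\HS}\prec\sqrt N .
\end{equation}
It\^o's formula gives
\[
\rd G_p=-G_p\,\rd\mathfrak{B}_t\,G_p+\langle G_p-M(z_p)\rangle G_p^2\,\rd t+\mathbf1_{\beta=1}N^{-1}G_p^3\,\rd t .
\]
Consequently, the drift of $\mathcal{R}_t:=\Tr\prod_p(G_p\Ao)$ has three kinds of terms. We estimate them by \eqref{eq:HS}.
\begin{itemize}
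\item The factor $\langle G_p-M(z_p)\rangle$ times a trace with four $\Ao$'s and five resolvents. This is $\prec(N\eta_t)^{-1}N^2\eta_t^{-1}$.
\item The covariations $N^{-1}\Tr(G_p\Ao\cdots G_q)\Tr(G_q\Ao\cdots G_p)$, with four $\Ao$'s in total. A trace of this form with one $\Ao$ is $\prec N\eta_t^{-1/2}$. With $m\ge2$ of them it is $\prec N^{m/2}\eta_t^{-1}$.
\item For $\beta=1$, the factor $N^{-1}$ times a trace with four $\Ao$'s and six resolvents. This is $\prec N\eta_t^{-2}$.
\end{itemize}
All of them are $\prec(N/\eta_t)^{3/2}$. Since $|\mathcal{R}_0|\lesssim NT^{-4}$, integration gives $|\E\mathcal{R}_T|\prec NT^{-4}+N^2\omega^{-1/2}$. This proves \eqref{eq:four}.
\end{proof}

The levels outside $J$ act on those in $J$ through the matrix
\[
B:=Y_{JJ^c}\,\bx_{J^c}^{-1}\,Y_{J^cJ}.
\]
The following consequences of Proposition \ref{prop:input}(c) are derived in Appendix \ref{app:sums}.

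\begin{lemma}[Window sums]\label{lem:sums}
For $k\le n\le\ell$ and intervals $I_1,I_2\subset[-n,n]$,
\[
\sum_{x_i\in I_1}Y_{ii}\prec n^{3/4},\qquad\sum_{x_i\in I_1,\,x_j\in I_2}|Y_{ij}|^2=|I_1||I_2|+\mathcal{O}_\prec(n^{7/4}).
\]
Moreover, $|J|^{-1}\Tr B=\mb+\mathcal{O}_\prec(k^{-2/15})$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:replace}}
We work on the event of Lemma \ref{lem:norm} for the three values $\omega_0:=N^{11\delta}$, $k$ and $\ell$ of $\omega$.

\smallskip\noindent\underline{Part (1): Removing the distant levels.}
Let $z=x_i+\mg w$ with $|x_i|\le R$. The $J$-block of $(\bx+sY+s^2\mb-z)^{-1}$ is $(\bx_J+sY_J-z-\cE)^{-1}$, where
\[
\cE=s^2Y_{JJ^c}(\bx_{J^c}+sY_{J^c}+s^2\mb-z)^{-1}Y_{J^cJ}-s^2\mb .
\]
On $J^c$ we have $|\bx|^{-1/2}\lesssim\cK_k$. Therefore
\[
\big\||\bx_{J^c}|^{-1/2}(sY_{J^c}+s^2\mb-z)|\bx_{J^c}|^{-1/2}\big\|\le N^{C\delta}k^{-1/10}.
\]
By \eqref{eq:apriori}, the columns of $|\bx_{J^c}|^{-1/2}Y_{J^cJ}$ have norms $\prec1$. A Neumann series thus gives
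\begin{equation}\label{eq:selfen}
\cE_{jl}=s^2(B-\mb)_{jl}+\mathcal{O}_\prec(N^{C\delta}k^{-1/10}).
\end{equation}

The same column bound shows that the trace norm of $B$ is $\prec k$. Also $\|B\|\lesssim k\|Y\|_k^2\le k^{4/5}$, so $\|B\|_{\HS}^2\prec k^{9/5}$. A rotation $U\mapsto UO$ in the window $J$ replaces $B$ by $O_J^*BO_J$. The second moments of a Haar conjugate satisfy
\[
\E_O\big|(O_J^*BO_J-|J|^{-1}\Tr B)_{jl}\big|^2\lesssim|J|^{-2}\|B\|_{\HS}^2\prec k^{-1/5}.
\]
By \eqref{eq:entry}, Lemma \ref{lem:sums} and Lemma \ref{lem:Haar} with $n=k$, we obtain $\|B-\mb\|_{\omega_0}\le k^{-1/11}$ with high probability. Together with \eqref{eq:selfen}, this gives $\|\cE\|_{\omega_0}\le N^{C\delta}k^{-1/11}$ for all the points $z$ under consideration.

Since $\|sY_J\|_{\omega_0}\le1/2$, Lemma \ref{lem:stab} applies. For small $\delta$ it shows that, in probability,
\[
Z_R(\bx,Y+s\mb)-Z_R(\bx_J,Y_J)\longrightarrow0 .
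\]

\noindent\underline{Part (2): The remaining block is Gaussian.}
Let $I=\{i:|x_i|\le\ell\}$ and $m=|I|$. By Lemma \ref{lem:Haar}, we may replace $Y_J$ by $(O_I^*Y_IO_I)_J$. By Lemmas \ref{lem:norm} and \ref{lem:sums}, the eigenvalues $\alpha_a$ of $Y_I/m$ satisfy
\begin{equation}\label{eq:alpha}
\sum_a\alpha_a\prec\ell^{-1/4},\qquad\sum_a\alpha_a^2=1+\mathcal{O}_\prec(\ell^{-1/4}),\qquad\max_a|\alpha_a|\lesssim\ell^{-1/10}.
\end{equation}
Condition on $(\bx,U)$. Let $\zeta_1,\dots,\zeta_m$ be independent standard real or complex Gaussian vectors indexed by $J$, and put $\mathcal{N}:=m^{-1}\sum_a\zeta_a\zeta_a^*$. The Gaussian representation of Haar columns gives
\[
(O_I^*Y_IO_I)_J\overset{\rd}{=}\mathcal{N}^{-1/2}\Big(\sum_a\alpha_a\zeta_a\zeta_a^*\Big)\mathcal{N}^{-1/2}.
\]
Here $\|\mathcal{N}-1\|=\mathcal{O}_P(k\ell^{-1/2})$, and the middle factor has norm $\mathcal{O}_P(k)$. So the right side equals $\sum_a\alpha_a(\zeta_a\zeta_a^*-1)$, up to an error of norm $\mathcal{O}_P(k^2\ell^{-1/2})+\mathcal{O}_\prec(\ell^{-1/4})$.

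Because $s\le\mg$, the first three derivatives of $V\mapsto\Psi(Z_R(\bx_J,V))$ are $\prec1$ with respect to the operator norm. The above error is therefore negligible. Each matrix $\zeta_a\zeta_a^*-1$ has the same mean and covariance as $X$. Replacing these matrices one at a time by independent copies of $X$ costs
\[
\mathcal{O}_\prec\Big(k^3\sum_a|\alpha_a|^3\Big)=\mathcal{O}_\prec(k^3\ell^{-1/10})=o(1).
\]
The resulting matrix has the law of $(\sum_a\alpha_a^2)^{1/2}X$. By \eqref{eq:alpha}, the scalar factor may be dropped. \qed

\section{The Gaussian model: Proof of Proposition \ref{prop:gauss}}\label{sec:gauss}

For a finite configuration $\bx$, let $F(z):=\sum_j(x_j-z)^{-1}$. We write $\xi$ for the $\mathrm{Sine}_\beta$ process and use the following classical facts; see \cite{Forrester}. Its correlation functions are determinants or Pfaffians of translation invariant kernels that vanish at infinity, so $\xi$ is stationary and mixing. Its truncated two-point function is integrable, so
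\begin{equation}\label{eq:var}
\operatorname{Var}\sum_jh(\xi_j)\lesssim\int|h|^2 .
\end{equation}

\subsection{Locality}

\begin{lemma}\label{lem:sub}
Let $\bx$ be deterministic, $\eta=\Im z>0$ and $\mathcal{G}=(\bx+sX-z)^{-1}$. Put $h:=\E\Tr\mathcal{G}$ and $\zeta:=z+s^2h$. Then $\E\|\mathcal{G}\|_{\HS}^2=\Im h/\eta$, and
\begin{equation}\label{eq:sub}
\operatorname{Var}\Tr\mathcal{G}\lesssim\frac{s^2}{\eta^3}\Im h,\qquad|h-F(\zeta)|\lesssim\frac{s^2}\eta\Big(1+\frac s\eta\Big)\|(\bx-\zeta)^{-1}\|_{\HS}\,\Im h .
\end{equation}
\end{lemma}

\begin{proof}
The identity follows from $\Im\mathcal{G}=\eta\mathcal{G}\mathcal{G}^*$. The variance bound is the Gaussian Poincar\'e inequality. Gaussian integration by parts gives
\[
(\bx-\zeta)\E\mathcal{G}=1+s^2\E[(\Tr\mathcal{G}-h)\mathcal{G}]+\mathbf1_{\beta=1}s^2\E\mathcal{G}^2 .
\]
Multiply by $(\bx-\zeta)^{-1}$, take the trace and apply the Cauchy--Schwarz inequality.
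\end{proof}

Let $g_i^r$ be the quantity $g_i(\bx,X)$ computed from the points with $|x_j-x_i|\le r$ and the corresponding block of $X$. With $y_j:=x_j-x_i$, set
\[
\varepsilon_r(i):=\Big|\sum_{|y_j|>r}\frac1{y_j}\Big|+r^{3/4}\sum_{|y_j|>r}\frac1{y_j^2}+r^{-1/20}\sum_{|y_j|\le r}\frac1{1+|y_j|}.
\]

\begin{lemma}[Truncation]\label{lem:trunc}
Fix $s_0>0$. As $r\to\infty$ and $\varepsilon_r(i)\to0$, we have $\E|g_i(\bx,X)-g_i^r|\to0$, uniformly in finite deterministic $\bx$ and in $0<s\le s_0$.
\end{lemma}

\begin{proof}
Assume $x_i=0$ and let $z=\mg w$, so that $\eta=\Im z\sim s$. Apply Lemma \ref{lem:sub} to the outer points $|x_j|>r$. For bounded $\zeta$, these points satisfy
\[
F(\zeta)=o(1),\qquad\|(\bx-\zeta)^{-1}\|_{\HS}^2=\frac{\Im F(\zeta)}{\Im\zeta}\lesssim r^{-3/4}.
\]
By \eqref{eq:sub}, the bound $|h|\le1$ therefore implies $h=o(1)$. This remains true if the coupling is lowered from $s$ to any $s'\in[0,s]$ at fixed $z$. At $s'=0$ we have $h=F(z)=o(1)$, so $h=o(1)$ at $s'=s$ by continuity.

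Taking imaginary parts in \eqref{eq:sub} now gives $\Im h\lesssim\eta r^{-3/4}$. Thus the outer resolvent $\mathcal{G}$ satisfies $\E\|\mathcal{G}\|_{\HS}^2\lesssim r^{-3/4}$, and $\Tr\mathcal{G}\to0$ in probability.

The inner block of the full resolvent is $(\bx_{\rm in}+sX_{\rm in}-z'-\cE)^{-1}$, where
\[
z':=z+s^2\Tr\mathcal{G},\qquad\cE:=s^2\big(X_{\rm in,out}\,\mathcal{G}\,X_{\rm out,in}-\Tr\mathcal{G}\big).
\]
The off-diagonal block of $X$ is independent of $\mathcal{G}$, so $\E|\cE_{jl}|^2\lesssim s^4r^{-3/4}$. Take $\omega=r^{1/4}$. On the inner points $\Tr\cK_\omega^2\lesssim r^{1/20}$, so \eqref{eq:entry} gives $\omega\eta^{-1}\|\cE\|_\omega=\mathcal{O}_P(r^{-3/40})$. Wick's formula gives
\[
\E\|X_{\rm in}\|_\omega^4\le\E\Tr(\cK_\omega^2X_{\rm in})^4\lesssim(\Tr\cK_\omega^2)^2\Tr\cK_\omega^4\lesssim r^{-1/10}.
\]
Hence Lemma \ref{lem:stab} removes $\cE$. Finally, $z'$ may be replaced by $z$, since $z'-z=o(\eta)$ in probability. All the quantities $g$ are bounded, so convergence in probability suffices.
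\end{proof}

We call a sequence of finite random configurations $\bx^{(n)}$ \emph{tame} if its correlation functions converge vaguely to those of $\xi$, and
\begin{equation}\label{eq:tame}
\Big|\sum_{|x_j|>r}\frac1{x_j}\Big|+r^{3/4}\sum_{|x_j|>r}\frac1{x_j^2}\longrightarrow0
\end{equation}
in probability as first $n\to\infty$ and then $r\to\infty$.

\begin{lemma}[Existence of the limit]\label{lem:limit}
For each $s_*\in[0,\infty)$ there is a number $\widetilde S_{s_*}$ such that, for every tame sequence and all $s=s_n\to s_*$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\E\big|Z_R(\bx^{(n)},X)-\widetilde S_{s_*}\big|=0 .
\]
Moreover, $\widetilde S_0=S_0(w)$.
\end{lemma}

\begin{proof}
Define $Z_R^r$ like $Z_R$, with $g_i^r$ in place of $g_i$. Moving the center in \eqref{eq:tame} from $0$ to a point of $[-R,R]$ changes the first sum by
\[
\mathcal{O}\Big(R\sum_{|x_j|>r}x_j^{-2}+r^{-1}\#\{j:||x_j|-r|\le R\}\Big).
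\]
The second sum is handled in the same way, and the third term of $\varepsilon_r(i)$ is $\mathcal{O}_P(r^{-1/20}\log r)$ in the limit. Hence $\max_{|x_i|\le R}\varepsilon_r(i)\to0$ in the same double limit. By Lemma \ref{lem:trunc} and uniform integrability,
\begin{equation}\label{eq:l1}
\lim_{r\to\infty}\limsup_{n\to\infty}\E|Z_R-Z_R^r|=0 .
\end{equation}

For fixed $r$ and $R$, the variable $Z_R^r$ converges in law to its analogue $Z_R^r(\xi)$ at $s=s_*$. If $s_*=0$, this analogue is defined with $g_i^r:=(X_{ii}-w)^{-1}$; here we use that the points of $\xi$ are simple. By stationarity, $m_r:=\E Z_R^r(\xi)$ does not depend on $R$. Given $\xi$, the variables $g_i^r$ at distance more than $2r$ are independent. Together with the ergodic theorem, this gives $Z_R^r(\xi)\to m_r$ in $L^1$ as $R\to\infty$.

By stationarity again, for $r'>r$ and all $R$,
\begin{equation}\label{eq:l2}
\E|Z_R^r(\xi)-Z_R^{r'}(\xi)|\le\frac12\E\sum_{|\xi_i|\le1}|g_i^r-g_i^{r'}| .
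\end{equation}
The sum $\sum_{r<|\xi_j|\le r'}\xi_j^{-1}$ is centered and has variance $\mathcal{O}(1/r)$ by \eqref{eq:var}. So Lemma \ref{lem:trunc} applies to the points within distance $r'$ of $\xi_i$. It shows that \eqref{eq:l2} tends to zero as $r\to\infty$, uniformly in $r'$. In particular, $m_r$ has a limit $\widetilde S_{s_*}$, and $\widetilde S_0=\E(X_{11}-w)^{-1}=S_0(w)$.

To conclude, compare $Z_R$ with $Z_R^{r'}$ by \eqref{eq:l1}, and $Z_R^{r'}(\xi)$ with $Z_R^r(\xi)$ by \eqref{eq:l2}. Then let $r'$, $R$ and $r$ tend to infinity in this order.
\end{proof}

\subsection{The eigenvalues are tame}
Rigidity holds only up to a factor $N^\xi$, so it does not imply \eqref{eq:tame}. The average over $E$ closes this gap.

\begin{lemma}\label{lem:tame}
If $E$ is uniform on $\cI$, then $\bx_J$ is tame. Moreover, its function $F$ satisfies $F(z_N)\to\ii\pi$ in probability whenever $\Im z_N\to\infty$ and $|z_N|\le\sqrt k$.
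\end{lemma}

\begin{proof}
The correlation functions converge by Proposition \ref{prop:input}(a). The function $\Phi(z):=\ii/(F(z)+\ii)$ is holomorphic in the upper half-plane, and $|\Phi|\le(1+\Im F)^{-1}\le1$. Let $\Phi_*:=1/(1+\pi)$. For fixed $r$ and $\Im z>r$, we have the Poisson formula
\begin{equation}\label{eq:poisson}
\Phi(z)=\int P_{\Im z-r}(y-\Re z)\,\Phi(y+\ii r)\,\rd y .
\end{equation}
If $|z|\le\sqrt k$, the region $|y|>k^{2/3}$ contributes $o(1)$.

For $|y|\le k^{2/3}$, shifting $E$ by $y/(N\rho_0)$ changes its law by $o(1)$ in total variation. By rigidity, this shift turns $F(\ii r)$ into $F(y+\ii r)+\mathcal{O}_\prec(k^{-1/3})$. Thus $\Phi(y+\ii r)$ and $\Phi(\ii r)$ have asymptotically the same law, uniformly in such $y$. Rigidity also gives $F(\ii\sqrt k)=\ii\pi+\mathcal{O}_\prec(k^{-1/2})$. Taking $z=\ii\sqrt k$ in \eqref{eq:poisson}, we find that $\E\Phi(\ii r)\to\Phi_*$ for every fixed $r$.

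All terms of $\Im F(\ii r)=\sum_jr/(x_j^2+r^2)$ are positive. Keeping finitely many of them and using \eqref{eq:var}, we get $\Im F(\ii r)\ge\pi-o(1)$ in probability as $N\to\infty$ and then $r\to\infty$. So $|\Phi(\ii r)|\le\Phi_*+o(1)$ in probability, while the mean of this bounded variable tends to $\Phi_*$. This forces $\Phi(\ii r)\to\Phi_*$. In other words,
\begin{equation}\label{eq:Fir}
F(\ii r)\longrightarrow\ii\pi\quad\text{in probability, as $N\to\infty$ and then $r\to\infty$.}
\end{equation}
Using \eqref{eq:poisson} once more gives $\E|\Phi(z_N)-\Phi_*|\le\E|\Phi(\ii r)-\Phi_*|+o(1)$. This proves the second claim.

It remains to check \eqref{eq:tame}. By \eqref{eq:Fir}, the quantity $r\sum_{|x_j|>r}x_j^{-2}\le2\Im F(\ii r)$ is tight. Furthermore,
\begin{equation}\label{eq:hr}
\sum_{|x_j|>r}\frac1{x_j}=\Re F(\ii r)+\sum_jh_r(x_j),\qquad h_r(x):=\frac{\mathbf1_{|x|>r}}x-\frac x{x^2+r^2}.
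\end{equation}
The function $h_r$ is odd, and $|h_r(x)|\le r^2/|x|^3$ for $|x|>r$. For fixed $C$, the points with $|x_j|\le Cr$ contribute $o(1)$ to the last sum by \eqref{eq:var}. The others contribute $\mathcal{O}_P(1/C)$. Now let $C\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gauss}}
For $s_*<\infty$, combine Lemmas \ref{lem:limit} and \ref{lem:tame} with Lemma \ref{lem:ident} below.

Let $s_*=\infty$. By Lemma \ref{lem:tame} and Vitali's theorem, along subsequences we have $F(\mg\,\cdot)\to\ii\pi$ locally uniformly in the upper half-plane, almost surely. Condition on $\bx_J$ and take $|x_i|\le R$. Apply Lemma \ref{lem:sub} to the configuration without $x_i$, at $z=x_i+\mg w$.

Now $\eta\sim s^2$. As long as $|h|\le4$, the point $\zeta/\mg$ stays in a compact subset of the upper half-plane. Then $F(\zeta)=\ii\pi+o(1)$ and $\|(\bx-\zeta)^{-1}\|_{\HS}\lesssim1/s$. Continuity in the coupling, as in Lemma \ref{lem:trunc}, gives $h\to\ii\pi$. Moreover, $\operatorname{Var}\Tr\mathcal{G}$ and $\E\|\mathcal{G}\|_{\HS}^2$ tend to zero.

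Let $X_i$ be the $i$-th column of $X$ without its diagonal entry. It is independent of $\mathcal{G}$, so $\langle X_i,\mathcal{G}X_i\rangle\to\ii\pi$ in probability. Therefore
\[
g_i(\bx_J,X)=\frac{\mg}{sX_{ii}-\mg w-s^2\langle X_i,\mathcal{G}X_i\rangle}\longrightarrow-\frac1{w+\ii\pi}=S_\infty(w).
\]
Finally, $(2R)^{-1}\#\{j:|\xi_j|\le R\}\to1$ in $L^1$ as $R\to\infty$. \qed

\section{Identification of the limit: A solvable circular model}\label{sec:circ}

\begin{lemma}\label{lem:ident}
For $0<s<\infty$, we have $\widetilde S_s=S_s(w)$.
\end{lemma}

By Lemma \ref{lem:limit}, we may compute $\widetilde S_s$ along any tame sequence. Let $\Theta=\operatorname{diag}(\theta_1,\dots,\theta_n)$ consist of the eigenangles in $(-\pi,\pi)$ of the COE or CUE. Independently, let $\vartheta$ be the circular Dyson Brownian motion \cite{CL},
\begin{equation}\label{eq:DBM}
\rd\vartheta_j=\sqrt{2/\beta}\,\rd b_j+\frac12\sum_{l\ne j}\cot\frac{\vartheta_j-\vartheta_l}2\,\rd t,\qquad\vartheta(0)=0 .
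\end{equation}
We evaluate it at the time $t_n:=\Lambda/n^2$, where $\Lambda=4\pi^2s^2$. With an independent Haar orthogonal or unitary matrix $O$, define
\[
\cU:=\ee^{\ii\Theta}\,O\ee^{\ii\vartheta}O^*,\qquad f^{(n)}(m):=\frac1n\E\sum_j\ee^{-\ii m\theta_j}(\cU^m)_{jj},\qquad m\ge1 .
\]

\subsection{Step (i): An exact formula}
Let $\alpha=2/\beta$, and let $J_\mu$ be the Jack polynomial with parameter $\alpha$ in the integral normalization. We use the following facts from \cite[Section VI.10]{Mac}; see also \cite{JM} and \cite[Chapters 11--12]{Forrester}. The power sum $p_m$ has the expansion
\[
p_m=\alpha m\sum_{|\mu|=m}\frac{d_\mu}{j_\mu}J_\mu,\qquad d_\mu:=\prod_{(i,j)\in\mu\setminus\{(1,1)\}}\big(\alpha(j-1)-(i-1)\big).
\]
Only partitions with at most $n$ rows contribute. For $\alpha=1$, the number $j_\mu$ is the squared hook product of $\mu$. For $\alpha=2$, it is the hook product of $(2\mu_1,2\mu_2,\dots)$. The $J_\mu$ are orthogonal for the circular ensemble, with
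\[
\E|J_\mu(\ee^{\ii\Theta})|^2=j_\mu\mathcal{N}_\mu,\qquad\mathcal{N}_\mu:=\prod_{(i,j)\in\mu}\frac{n+\alpha(j-1)-(i-1)}{n+\alpha j-i}.
\]
The generator $\mathcal{L}$ of \eqref{eq:DBM} satisfies
\[
\mathcal{L}J_\mu=-\beta^{-1}e_\mu J_\mu,\qquad e_\mu:=\sum_i\mu_i\Big(\mu_i+\frac\beta2(n+1-2i)\Big).
\]
Finally, Schur and zonal polynomials obey the product formula $\E_OJ_\mu(\cU)=J_\mu(\ee^{\ii\Theta})J_\mu(\ee^{\ii\vartheta})/J_\mu(1)$; see \cite[Theorem 7.2.5]{Muirhead} for the zonal case.

By It\^o's formula, $\E J_\mu(\ee^{\ii\vartheta})=\ee^{-t_ne_\mu/\beta}J_\mu(1)$. Hence
\[
\mathcal{P}(\Theta):=\E[\Tr\cU^m\,|\,\Theta]=\alpha m\sum_\mu\frac{d_\mu}{j_\mu}\ee^{-t_ne_\mu/\beta}J_\mu(\ee^{\ii\Theta}).
\]
On the other hand, $\partial_{\theta_j}\mathcal{P}=\ii m\,\E[(\cU^m)_{jj}\,|\,\Theta]$. Integration by parts against the circular density gives
\[
m^2nf^{(n)}(m)=\sum_j\E\big[\overline{\partial_{\theta_j}p_m}\,\partial_{\theta_j}\mathcal{P}\big]=-\beta\,\E\big[\overline{p_m}\,\mathcal{L}\mathcal{P}\big].
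\]
By orthogonality, we conclude that
\begin{equation}\label{eq:exact}
f^{(n)}(m)=\frac{\alpha^2}n\sum_{|\mu|=m}e_\mu\,\ee^{-t_ne_\mu/\beta}\,\frac{d_\mu^2}{j_\mu}\,\mathcal{N}_\mu .
\end{equation}

\subsection{Step (ii): Asymptotics}
We show that, for every $\Lambda\ge0$,
\begin{equation}\label{eq:fn}
f^{(n)}(m)\longrightarrow f_\beta(\Lambda,\tau)\qquad\text{as}\quad m/n\to\tau>0 .
\end{equation}
For $\beta=2$, the factor $d_\mu$ vanishes unless $\mu=(m-r,1^r)$, where $0\le r<m\wedge n$. Then $d_\mu^2/j_\mu=m^{-2}$, $\mathcal{N}_\mu=1$ and $e_\mu=m(n+m-1-2r)$. So \eqref{eq:exact} is a Riemann sum for \eqref{eq:f2}.

For $\beta=1$, the factor $d_\mu$ vanishes if $(3,2)\in\mu$. The partition $(m)$ has $d_\mu^2/j_\mu\sim m^{-3/2}$ and contributes $\mathcal{O}(n^{-1/2})$. The others are $\mu=(a,b,1^c)$, with $a\ge b\ge1$ and $0\le c\le n-2$. For these, $|d_\mu|=(2a-2)!!\,(2b-3)!!\,(c+1)!$, and the hook product gives
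\[
\frac{d_\mu^2}{j_\mu}=\frac{(2a-2)!!\,(2b-3)!!}{(2a-1)!!\,(2b-2)!!}\cdot\frac{(c+1)(2a-2b+1)}{(2a+c+1)(2a+c)(2b+c)(2b+c-1)} .
\]
Let $(a,b,c)/n\to(y_1,y_2,y_3)$, with all $y_i>0$. The first fraction is asymptotic to $(2\sqrt{ab})^{-1}$. Moreover,
\[
\mathcal{N}_\mu\to\frac{1-y_3}{\sqrt{(1+2y_1)(1+2y_2)}},\qquad\frac{2e_\mu}{n^2}\to Q:=y_1(1+2y_1)+y_2(1+2y_2)+y_3(1-y_3).
\]
Thus $n^2$ times the corresponding term of \eqref{eq:exact} converges to
\begin{equation}\label{eq:dens}
\frac{2(y_1-y_2)\,y_3(1-y_3)\,Q\,\ee^{-\Lambda Q/2}}{\sqrt{y_1y_2(1+2y_1)(1+2y_2)}\,(2y_1+y_3)^2(2y_2+y_3)^2}.
\end{equation}
Both the rescaled terms and \eqref{eq:dens} are bounded by $C(y_1y_2)^{-1/2}(y_2+y_3)^{-1}$, locally uniformly in $\tau>0$. This function is integrable on the triangle $y_1\ge y_2\ge0$, $y_3=\tau-y_1-y_2\ge0$. So \eqref{eq:exact} converges to the integral of \eqref{eq:dens} over the part $y_3\le1$ of the triangle. The substitution $u=y_1+y_2$, $v=y_1-y_2$ turns this integral into \eqref{eq:f1}. This proves \eqref{eq:fn}.

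For $\Lambda=0$ we have $f^{(n)}=1$. In particular, $f_\beta(0,\tau)=1$.

\subsection{Step (iii): Comparison with the Gaussian model}
Let $\mathbf{t}:=\tan(\Theta/2)$ and $\bx^{(n)}:=n\mathbf{t}/\pi$. This sequence is tame. Indeed, its correlation functions converge to those of $\xi$, and its intensity is even and at most one. The bound \eqref{eq:var} holds for it uniformly in $n$, because $\E|p_m(\ee^{\ii\Theta})|^2\le2n$ for all $m\ge1$ \cite{Haake}. These facts give \eqref{eq:tame}.

Next, let $\vartheta'$ solve \eqref{eq:DBM} with $1/x$ in place of $\frac12\cot\frac x2$, and with the same Brownian motions. This is the usual Dyson Brownian motion \cite[Section 4.3]{AGZ}. Hence $O\vartheta'O^*=\sqrt{t_n}X$ for a GOE or GUE matrix $X$, and $\sup_{t\le t_n}\|\vartheta'\|=\mathcal{O}_P(n^{-1/2})$. As long as $\|\vartheta\|\le1$, the difference $d=\vartheta-\vartheta'$ of the ordered solutions satisfies
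\[
\dot d_j=\sum_{l\ne j}\frac{d_l-d_j}{(\vartheta_j-\vartheta_l)(\vartheta_j'-\vartheta_l')}+\mathcal{O}(n\|\vartheta\|).
\]
The denominators are positive. By the maximum principle, $\|d\|\lesssim nt_n\sup_{t\le t_n}\|\vartheta\|$, and so $\|d\|=\mathcal{O}_P(n^{-3/2})$. Therefore $\mathbf{c}:=O\tan(\vartheta/2)O^*$ satisfies
\begin{equation}\label{eq:couple}
\|\mathbf{c}\|=\mathcal{O}_P(n^{-1/2}),\qquad\|n\mathbf{c}/\pi-sX\|=\mathcal{O}_P(n^{-1/2}).
\end{equation}

Take $j$ with $|x_j^{(n)}|\le R$, and put $\theta:=\theta_j+2\pi\mg w/n$ and $z:=\tan(\theta/2)$. Then $nz/\pi=x_j^{(n)}+\mg w+o(1)$. Applying $\ee^{\ii y}=(1+\ii\tan\frac y2)/(1-\ii\tan\frac y2)$ to the three exponentials, we obtain the identity
\[
(\cU-\ee^{\ii\theta})^{-1}=\frac{1-\ii z}{2\ii}\,\frac{1-\ii\mathbf{c}}{1+z\mathbf{c}}\,\Big(\mathbf{t}+\frac{\mathbf{c}-z}{1+z\mathbf{c}}\Big)^{-1}(1-\ii\mathbf{t}).
\]
By \eqref{eq:couple}, the fraction inside the large parentheses is $\mathbf{c}-z+\mathcal{O}_P(n^{-2})$ in norm. Also $\mathbf{t}_{jj}=\mathcal{O}(1/n)$. Taking the $(j,j)$ entry, we get, up to an error that vanishes in probability,
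\[
g_j(\bx^{(n)},X)\approx\frac{2\pi\ii\mg}n\,\ee^{\ii\theta}(\cU-\ee^{\ii\theta})^{-1}_{jj}=\frac{2\pi\ii\mg}n\sum_{m\ge1}\ee^{2\pi\ii\mg wm/n}\,\ee^{\ii m\theta_j}(\cU^{-m})_{jj}.
\]
Both sides are bounded. The right side is unchanged by a common rotation of all the $\theta_l$, and so is their law. Hence, by \eqref{eq:fn} and $|f^{(n)}|\le1$,
\begin{align*}
\E Z_R(\bx^{(n)},X)&=\frac{2\pi\ii\mg}n\sum_{m\ge1}\ee^{2\pi\ii\mg wm/n}\,\overline{f^{(n)}(m)}+o(1)\\
&\longrightarrow2\pi\ii\mg\int_0^\infty\ee^{2\pi\ii\mg w\tau}f_\beta(\Lambda,\tau)\,\rd\tau=S_s(w).
\end{align*}
This holds for every $R$, and Lemma \ref{lem:ident} follows from Lemma \ref{lem:limit}. \qed

\appendix
\section{Additional proofs}\label{app}

\subsection{Comparison of entry distributions: Proof of Lemma \ref{lem:gft}}\label{app:gft}
We use the four moment method \cite{TV} for $Z_\eta$ with $\eta=N^{-1-2\delta}$. Replace the independent entries of $W$ one at a time by those of $W'+\sqrt TW_G$.

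The local law in Proposition \ref{prop:input}(a) applies to each intermediate matrix, with both deformations $D$ and $D+\Delta A$. Since $y\Im G_{aa}(E+\ii y)$ increases in $y$, it implies that all entries of the resolvents $G,G'$ in \eqref{eq:Zeta} are $\prec N^{C\delta}$. By a resolvent expansion, this remains true when one entry of the matrix is multiplied by any factor in $[0,1]$. The identity $GG^*=\Im G/\Im z$ then shows that the entries of a product of two such resolvents are $\prec N^{1+C\delta}$. Those of a product of three are $\prec N^{2+C\delta}$.

Consider a derivative of $\Tr GG'$ of order at most five in one matrix entry. It is a sum of products of resolvent entries, each multiplied by either one entry of a triple product or two entries of double products. Since $\gamma/N\lesssim N^{-2+2\delta}$, the corresponding derivatives of $Z_\eta$ are $\prec N^{C\delta}$.

Let $\Psi$ be smooth and compactly supported. Taylor expansion to fifth order shows that the $\mathcal{O}(N^2)$ replacements change $\E\Psi(Z_\eta)$ by at most
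\[
N^{2+C\delta}\big(TN^{-2}+N^{-5/2}\big)=o(1).
\]
So convergence in probability to a constant transfers between the two ensembles. \qed

\subsection{Window sums: Proof of Lemma \ref{lem:sums}}\label{app:sums}
Let $y=\sqrt n$, $|u|\le n$, $|\zeta|\le2n$ and $\Im\zeta\ge y$. We claim that
\begin{equation}\label{eq:micro}
\sum_iP_y(x_i-u)Y_{ii}\prec y^{-1/2},\qquad\sum_{i,j}P_y(x_i-u)\frac{|Y_{ij}|^2}{x_j-\zeta}=\mb+\ii\pi+\mathcal{O}_\prec(y^{-1/2}).
\end{equation}
This is Proposition \ref{prop:input}(c) with $r\sim\ell/N$, written in microscopic variables. Indeed, replacing $A_j$ by $A-\ma(E)$ changes $Y$ by a scalar of size $\mathcal{O}(\ell N^{-1/2})$. This is negligible by \eqref{eq:ETH} and \eqref{eq:apriori}.

If $z_1,z_2$ lie in opposite half-planes, the fraction in (c) is $\mathcal{O}(\ell^2/N)$. This holds because both factors of its numerator are $\mathcal{O}(\ell/N)$, while its denominator has modulus $\gtrsim\eta$. Hence the deterministic approximation of $\langle\Im G(z_1)\Ao G(z_2)\Ao\rangle$ for $\Im z_1,\Im z_2>0$ is $\pi\rho_0\mc+\mathcal{O}(\eta_0+\ell^2/N)$. Since $\mc/(\rho_0\sigma^2)=\mb+\ii\pi$, we obtain \eqref{eq:micro}.

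Now integrate \eqref{eq:micro} over $u\in I_1$. For the double sum, also take the imaginary part at $\Im\zeta=y$ and integrate over $\Re\zeta\in I_2$. This gives the first two claims with $\mathbf1_{I_p}*P_y$ in place of $\mathbf1_{I_p}$. To remove the smoothing, note that $\sum_i|\mathbf1_{I_p}*P_y-\mathbf1_{I_p}|(x_i)\prec y$. Indices with $|x_i|\le\sqrt N$ are then handled by \eqref{eq:ETH}, at the cost $y$ in the single sum and $ny$ in the double sum. For the other indices, the weights are $\lesssim nyN^{-1/2}/|x_i|$. Their contribution is negligible by \eqref{eq:apriori} and $|Y_{ii}|\prec1+|x_i|N^{-1/2}$.

For the last claim, use the function $h_k$ from \eqref{eq:hr} to write
\[
\Tr B=\sum_{i\in J}\sum_j|Y_{ij}|^2\Big(\Re\frac1{x_j-\ii k}+h_k(x_j)\Big).
\]
By \eqref{eq:micro} with $n=k$ and the same removal of the smoothing, the first part is $2k\mb+\mathcal{O}_\prec(k^{3/4})$.

For the second part, take $n=k^{16/15}$. On $[-n,n]$, the function $h_k$ has integral zero and is a superposition of indicators of intervals with total weight $\mathcal{O}(1/k)$. So this range contributes $\prec n^{7/4}/k=k^{13/15}$. Outside it, $|h_k(x)|\le(k/n)^2/|x|$, and \eqref{eq:apriori} gives the same bound. Since $|J|=2k+\mathcal{O}_\prec(1)$, the claim follows. \qed

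\subsection{The limit function and the variance}\label{app:f}

\begin{proof}[Proof of Lemma \ref{lem:f}]
We showed in Section \ref{sec:circ} that $f_\beta(0,\tau)=1$. So $f_\beta(\Lambda,\tau)$ is the mean of $\ee^{-\Lambda Q/2}$ under a probability measure that depends only on $\tau$. On the domains of integration,
\[
\tau|1-\tau|\le Q\lesssim\tau(1+\tau).
\]
The lower bound gives the upper bound on $f_\beta$. Integrating over $\tau$ then gives $\int\phi_s\lesssim1$. The upper bound gives $1-\phi_s(u)\lesssim u(1+u)$, which is continuity at $u=0$. Continuity for $0<s,u<\infty$ follows by dominated convergence, using the bound below \eqref{eq:dens} after rescaling by $\tau$.

As $\tau\to0$, we have $Q=\tau+\mathcal{O}(\tau^2)$. This gives continuity at $s=\infty$. As $\tau\to\infty$, we have $Q=\tau^2+\mathcal{O}(\tau)$ for $\beta=2$, and $Q=\tau^2+v^2+\mathcal{O}(\tau)$ for $\beta=1$. In the latter case, the region $v\le(1-c)\tau$ has mass $\mathcal{O}(\tau^{-2})$ for each fixed $c>0$. Thus $Q/\tau^2\to2/\beta$ in probability, which gives continuity at $s=0$.

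Finally, let $\tau=1$. For $\beta=2$, the region $1-u\le1/\Lambda$ contributes $\gtrsim\Lambda^{-2}$. For $\beta=1$, the region $u\le1/(2\Lambda)$ contributes $\gtrsim\int_0^{1/(2\Lambda)}u^3\,\rd u\sim\Lambda^{-4}$.
\end{proof}

It remains to verify that $\sigma\sim1$; compare \cite[Theorem 2.9]{equi}. The upper bound follows from \eqref{eq:Mfacts}. Put $\zeta_1:=-\ii\langle M\Im M\rangle$ and $\zeta_2:=-\ii\langle M(\Im M)\Ao\rangle$. Then $1-\langle M^2\rangle=2\zeta_1$ and $\langle M^2\Ao\rangle=-2\zeta_2$. Since $\Re\zeta_1>0$, we have $\Re(\zeta_2^2/\zeta_1)\le(\Re\zeta_2)^2/\Re\zeta_1$. Therefore \eqref{eq:c} gives
\[
(\pi\rho_0\sigma)^2\ge\langle(\Ao\Im M)^2\rangle-\frac{\langle\Ao(\Im M)^2\rangle^2}{\langle(\Im M)^2\rangle}=\min_{c\in\mathbf{R}}\big\langle((A-c)\Im M)^2\big\rangle\gtrsim\langle A^2\rangle=1 .
\]

\end{document}
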